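\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{addendum}[theorem]{Addendum}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\B}{{\mathbb B}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\ch}{{\rm c}}

\title[Singular loci and discriminants on ball quotients]{Singular loci of
foliations and discriminants of fibrations on ball quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

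\begin{document}

\begin{abstract}
Let $X$ be a compact quotient of the complex ball. We show that the singular
locus of a holomorphic foliation of dimension $k$ and codimension $m$ on $X$ has
dimension at least $\min\{m-2,\frac{k}{2}-1\}$, and that it is infinite if
$k\geq 3$ and $m\geq 2$. No transverse structure is assumed. For $k\geq 2m-2$ the
bound is within one of the optimal one.

For a map from $X$ onto any projective manifold $Y$ with $0<\dim Y<\dim X$ we
show that the discriminant divisor is big and that the regular values form a
quasi-affine variety. The discriminant is ample if $Y$ is an abelian variety, and
also if $Y$ is a ball quotient and the map is equidimensional. This confirms a
suggestion of Koziarz and Mok.
\end{abstract}

\maketitle
\tableofcontents

Let $\B^n\subset\C^n$ be the unit ball, and let $X=\Gamma\backslash\B^n$ be its
quotient by a torsion free cocompact lattice. We ask how large the singular locus
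of a holomorphic foliation on $X$ has to be, and how large the set of critical
values of a map from $X$ onto a manifold of smaller dimension has to be.
Throughout, $k\geq 1$ is the dimension of the leaves or of the general fibres,
and $m=n-k\geq 1$ is their codimension.

Both questions were studied by Koziarz and Mok \cite{KM10}, after Liu
\cite{Li96} had shown that a two dimensional ball quotient admits no submersion
onto a curve. They proved that the critical locus of a generically submersive
equivariant map $\B^n\to\B^m$ has dimension at least $m-1$, and that the same
holds for the degeneracy locus of $m$ holomorphic one-forms
\cite[Theorems 3 and 4]{KM10}. For a map onto a ball quotient, a torus or $\BP^m$
they proved that the set of regular values contains no compact curve
\cite[Theorem 2]{KM10}. They suggested that the divisorial part of the set of
critical values should resemble an ample divisor, and they left open whether
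critical values have to exist for other targets.

In all these cases the normal bundle of the foliation carries a transverse metric
of constant curvature. Its Chern classes are therefore multiples of the powers of
a single class, which is controlled by the Schwarz Lemma. In this article we
make no such assumption.

A {\em foliation} $\sF$ on $X$ is a saturated subsheaf $T_\sF\subset T_X$ of rank
$k$ which is closed under the Lie bracket. Its normal sheaf is $\sN=T_X/T_\sF$,
and its {\em singular locus} $S$ is the set where $\sN$ is not locally free. We
put $\dim\emptyset=-1$.

\begin{theorem}\label{foliation}
Let $\sF$ be a foliation of dimension $k$ and codimension $m$ on $X$. Then $S$ is
non-empty, and
$$
\dim S\ \geq\ \min\Big\{\,m-2,\ \frac{k}{2}-1\,\Big\}.
$$
\end{theorem}

In codimension two the Hodge-Riemann relations give the optimal bound.

\begin{addendum}\label{codim2}
If $m=2$ and $k\geq 3$, then $\dim S\geq 1$.
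\end{addendum}

Taken together, the two statements imply:

\begin{corollary}\label{isolated}
A foliation on $X$ with finitely many singular points has codimension one or
dimension at most two.
\end{corollary}

On $\BP^n$ a lower bound for $\dim S$ follows at once from Bott's Vanishing
Theorem, because $\ch_1(\sN)$ is ample (see \cite{Bo70} and \cite{BB72}). This
argument is not available on $X$, where all the Chern classes
$\ch_1(\sN),\ldots,\ch_m(\sN)$ may vanish.

Next consider a surjective holomorphic map $f:X\to Y$ onto a projective manifold
of dimension $m$. Let $\Sigma\subset Y$ be the set of critical values, let
$Y_0=Y\setminus\Sigma$, and let $\Delta_1,\ldots,\Delta_r$ be the components of
$\Sigma$ of dimension $m-1$.

\begin{definition}\label{discdef}
Write $\chi_0$ for the topological Euler characteristic of a smooth fibre of $f$,
and $\chi_i$ for that of the fibre over a general point of $\Delta_i$. The
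{\em discriminant} of $f$ is the divisor
$$
\Delta=(-1)^{k+1}\sum_{i=1}^r(\chi_i-\chi_0)\cdot\Delta_i .
$$
\end{definition}

We will write $\lambda=\frac{1}{n+1}\ch_1(K_X)$.

\begin{theorem}\label{discriminant}
For every such map $f:X\to Y$ the following holds:
\begin{enumerate}
\item[a.] All the coefficients of $\Delta$ are positive, and numerically
$$
\Delta\equiv\binom{n+1}{k+1}\cdot
f_*\Big(\big(\lambda-\tfrac{1}{m+1}f^*K_Y\big)^{k+1}\Big).
$$
\item[b.] The divisor $\Delta$ is big.
\item[c.] The variety $Y_0$ of regular values is quasi-affine.
\end{enumerate}
\end{theorem}

In particular $Y_0$ contains no compact curve, whatever the target is. For the
targets considered in \cite{KM10} one can say more.

\begin{addendum}\label{ample}
The discriminant $\Delta$ is ample in each of the following cases:
\begin{enumerate}
\item[i.] $Y$ is an abelian variety or a projective space.
\item[ii.] $Y$ is a ball quotient and $f$ is equidimensional.
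\item[iii.] $Y$ is a ball quotient of dimension two.
\end{enumerate}
\end{addendum}

Two points remain open. For $m\geq 3$ we do not know whether
Theorem~\ref{foliation} holds with the bound $\min\{m,k\}-1$. By
Example~\ref{oneforms} that bound would be optimal for $m\leq k$, and for
$k\geq 2m-2$ ours falls short of it by one. We also do not know whether the
equidimensionality is needed in Addendum~\ref{ample},~ii).

Both theorems rest on a semipositive form $\sigma$ which represents, away from
$S$, the class
\begin{equation}\label{defv}
v=\lambda-h,\mbox{ \ \ where \ \ }h=-\frac{\ch_1(\sN)}{m+1}.
\end{equation}
It is constructed in Section~\ref{form} from the metric of $X$ alone, and it
gives a strict inequality of Arakelov type:

\begin{proposition}\label{inequality}
If $\dim S\leq m-2$, then $v^{k+1}.\lambda^{m-1}>0$.
\end{proposition}

In Section~\ref{chern} we show that this intersection number would be zero if $S$
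were too small. Playing a Chern class identity against a semipositive form is the
method of Cao and Mok \cite{CM90} and of \cite{KM10}, where the identity is due
to Feder \cite{Fe65}. In our situation the identities contain the unknown higher
Chern classes of $\sN$, and both they and Bott's Vanishing Theorem hold only in a
range of degrees limited by $\dim S$. The main task is to eliminate the unknown
classes within this range. Section~\ref{class} determines the class of the
discriminant, and Section~\ref{positivity} derives its positivity by integrating
$\sigma^{k+1}$ over the fibres.

\section{A semipositive form attached to a foliation}\label{form}

We write $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$. For a real form
$\tau=\frac{\sqrt{-1}}{2\pi}\sum\tau_{ij}dz_i\wedge d\bar z_j$ and a tangent
vector $w$ put $\tau[w]=\sum\tau_{ij}w_i\bar w_j$. The invariant metric on $\B^n$
is normalized by
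$$
\|w\|^2=\omega[w],\mbox{ \ \ with \ \ }\omega=-dd^c\log(1-|z|^2).
$$
The dual metric is
\begin{equation}\label{dualmetric}
\Big\|\sum a_idz_i\Big\|^2=(1-|z|^2)\cdot
\Big(\sum|a_i|^2-\Big|\sum a_iz_i\Big|^2\Big).
\end{equation}
On $X$ the form $\omega$ represents $\lambda$. The bundle $\Omega^1_X$ is ample,
since the bisectional curvature is negative. By Hirzebruch's Proportionality
Principle one has in rational cohomology
\begin{equation}\label{proportional}
\ch(T_X)=(1-\lambda)^{n+1}.
\end{equation}

\subsection{The curvature formula}
Consider a foliation without singularities on an open subset $U$ of $X$. Locally
it is defined by a submersion $g=(g_1,\ldots,g_m)$, and we put
\begin{equation}\label{defsigma}
\sigma=\omega+\frac{1}{m+1}\,dd^c\log\|dg_1\wedge\cdots\wedge dg_m\|^2 .
\end{equation}
A different choice of $g$ multiplies $dg_1\wedge\cdots\wedge dg_m$ by a
holomorphic unit, so $\sigma$ is a closed form on $U$.

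To compute $\sigma$ at a given point we lift to $\B^n$, apply an automorphism of
$\B^n$, and compose $g$ with an affine automorphism of $\C^m$. In this way we may
assume that the point is the origin and that
\begin{equation}\label{normalized}
g_j=z_j+O(|z|^2)\mbox{ \ \ for \ \ }j=1,\ldots,m.
\end{equation}

\begin{lemma}\label{curvature}
Under the normalization (\ref{normalized}) one has at the origin
$$
(m+1)\cdot\sigma[w]=\sum_{a>m}|w_a|^2+
\sum_{j\leq m}\ \sum_{a>m}\Big|\sum_{i=1}^n w_i\,\partial_i\partial_ag_j(0)\Big|^2 .
$$
Hence $\sigma$ is semipositive, it is positive on the leaves, and each vector $w$
with $\sigma[w]=0$ is orthogonal to the leaves.
\end{lemma}

\begin{proof}
Let $J$ be the $m\times n$ Jacobian matrix of $g$. By (\ref{dualmetric}) the Gram
matrix $G=(\langle dg_i,dg_j\rangle)$ is
\begin{equation}\label{gram}
G=(1-|z|^2)\cdot\big(JJ^*-(Jz)(Jz)^*\big).
\end{equation}
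Therefore
$$
\det G=(1-|z|^2)^m\cdot\det(JJ^*)\cdot\big(1-(Jz)^*(JJ^*)^{-1}Jz\big),
$$
and the last factor is $1-\sum_{j\leq m}|z_j|^2+O(|z|^3)$. Write $J=(A,B)$ with
$A$ a square matrix, so that $A(0)={\rm Id}$ and $B(0)=0$. For $C=A^{-1}B$ one has
$\det(JJ^*)=|\det A|^2\det({\rm Id}+CC^*)$. At the origin this gives
$$
(dd^c\log\det G)[w]=-m|w|^2+|dB(w)|^2-\sum_{j\leq m}|w_j|^2 ,
$$
where $|dB(w)|^2$ is the sum of the squared absolute values of the entries.
Adding $(m+1)|w|^2$ one obtains the formula.
\end{proof}

\subsection{Strict positivity}
The next lemma uses a rank argument for Hermitian kernels, which goes back to
Calabi \cite{Ca53} and Umehara \cite{Um87}.

\begin{lemma}\label{length}
Let $z(t)$ be a non-constant holomorphic map from a disk to $\B^n$, and let
$\theta=\sum a_i(t)dz_i$ be a holomorphic section of $z^*\Omega^1_{\B^n}$. If
$\|\theta\|$ is constant, then $\theta=0$.
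\end{lemma}

\begin{proof}
Assume that $\|\theta\|=1$, and put $b=\sum a_iz_i$. Polarizing
(\ref{dualmetric}) one finds for all $s$ and $t$
$$
\sum_{i=1}^n a_i(s)\overline{a_i(t)}-b(s)\overline{b(t)}=
\frac{1}{1-\sum z_i(s)\overline{z_i(t)}}=
\sum_{\nu\in{\mathbb N}^n}\frac{|\nu|!}{\nu!}\,z(s)^\nu\,\overline{z(t)^\nu}.
$$
Let $s$ and $t$ run through $n+2$ points with distinct images in $\B^n$. The
matrix on the left has rank at most $n+1$. The one on the right is positive
definite, since polynomials take arbitrary values on a finite set. This is a
contradiction.
\end{proof}

\begin{proposition}\label{strict}
Let $Z$ be a non-empty connected open subset of a fibre of $g$, and let
$\xi\in\C^m$ be non-zero. Then there is a point of $Z$ at which $\sigma[w]>0$ for
all tangent vectors $w$ with $dg(w)=\xi$.
\end{proposition}

\begin{proof}
Otherwise Lemma~\ref{curvature} shows that the lift $w$ of $\xi$ which is
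orthogonal to $Z$ satisfies $\sigma[w]=0$ at each point of $Z$. The covector
$\theta=\langle\,\cdot\,,w\rangle$ is conormal to $Z$. So $\theta=\sum u_jdg_j$
for smooth functions $u_j$ on $Z$, and
\begin{equation}\label{xi}
\xi_i=dg_i(w)=\langle dg_i,\theta\rangle=\sum_j G_{ij}\bar u_j .
\end{equation}

We claim that the $u_j$ are holomorphic. To check this at a given point we may
assume (\ref{normalized}), since the normalization changes $(u_j)$ by a constant
matrix. Then $G(0)={\rm Id}$ and $\bar u_j(0)=w_j$, and (\ref{gram}) gives
$\partial_aG_{ij}(0)=\partial_a\partial_jg_i(0)$. The vectors $\partial_a$ with
$a>m$ span the tangent space of $Z$ at the origin. Applying them to (\ref{xi})
one finds
$$
0=\sum_{j\leq m}w_j\,\partial_a\partial_jg_i(0)+\partial_a\bar u_i(0).
$$
The sum is zero by Lemma~\ref{curvature}, and the claim follows.

Now $\|\theta\|^2=\theta(w)=\sum u_i\xi_i$ is holomorphic and real on $Z$, hence
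constant. Since $\theta\neq0$ and $\dim Z\geq1$, this contradicts
Lemma~\ref{length}.
\end{proof}

\subsection{Extension over the singular locus}

\begin{lemma}\label{extension}
Assume that $U$ is Zariski open and dense. Let $\sM$ be an invertible sheaf on
$X$, together with a map $\sM\to\Omega^m_X$ which identifies $\sM|_U$ with the
determinant of the conormal bundle. Then there are a projective manifold
$\tilde X$, a birational morphism $\pi:\tilde X\to X$ which is an isomorphism over
$U$, and an effective divisor $E$ with $\pi(E)\subset X\setminus U$, such that
$\sigma$ extends to a smooth semipositive form $\tilde\sigma$ on $\tilde X$ with
class
$$
\pi^*\Big(\lambda-\frac{\ch_1(\sM)}{m+1}\Big)-\frac{E}{m+1}.
$$
\end{lemma}

\begin{proof}
Choose $\pi$ such that the ideal generated by the coefficients of
$\sM\to\Omega^m_X$ becomes invertible, equal to $\sO_{\tilde X}(-E)$. Then
$\pi^*\sM(E)$ is a subbundle of $\pi^*\Omega^m_X$. Let $\rho$ be its Chern form
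for the induced metric, and put $\tilde\sigma=\pi^*\omega-\frac{1}{m+1}\rho$. Over
$U$ this is the form (\ref{defsigma}), so it is semipositive by continuity.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{inequality}]
Since $S$ has codimension at least two, Lemma~\ref{extension} applies to
$U=X\setminus S$ and $\sM=\det(\sN)^{-1}$. The class $\pi^*\lambda^{m-1}$
vanishes on $E$, because $\dim\pi(E)\leq m-2$. Hence
$$
v^{k+1}.\lambda^{m-1}=\int_U\sigma^{k+1}\wedge\omega^{m-1}.
$$
The integrand is non-negative. If it were identically zero, $\sigma$ would have
rank $k$ everywhere, and $dg$ would map its kernel onto $\C^m$. This is excluded
by Proposition~\ref{strict}.
\end{proof}

\section{Chern classes of the normal sheaf and the dimension of the singular
locus}\label{chern}

Let $\sF$ be a foliation on $X$, and let $d=\dim S$. We only use the classes
$c_i=\ch_i(\sN)\in H^{2i}(X,\Q)$ with $1\leq i\leq m$. Polynomials in these
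classes are graded by $\deg c_i=i$.

Let $r_1,\ldots,r_m$ be formal roots, with
$\prod(1+r_i)=1+c_1+\cdots+c_m$. With $h$ as in (\ref{defv}) put
$$
t_0=h,\mbox{ \ \ and \ \ }t_i=r_i+h\mbox{ \ for \ }1\leq i\leq m.
$$
Let $b_i$ be the complete symmetric function of degree $i$ in $t_0,\ldots,t_m$.
It is a polynomial of degree $i$ in $c_1,\ldots,c_m$. One has $b_0=1$, and $h$ was
chosen such that
\begin{equation}\label{bone}
b_1=0.
\end{equation}

\begin{lemma}\label{relations}
Assume that $j\leq n-d-1$.
\begin{enumerate}
\item[i.] If $j>m$, each monomial of degree $j$ in $c_1,\ldots,c_m$ is zero in
$H^{2j}(X,\Q)$.
\item[ii.] If $j>k$, one has in $H^{2j}(X,\Q)$
\begin{equation}\label{relation}
\sum_{i=0}^j\binom{j+m}{m+i}\,v^{j-i}\,b_i=0.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Put $U=X\setminus S$. The kernel of $H^{2j}(X,\Q)\to H^{2j}(U,\Q)$ is a quotient
of $H_{2n-2j}(S,\Q)$, which is zero. So it is enough to argue on $U$.

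Bott's Vanishing Theorem \cite{Bo70} says that for a non-singular holomorphic
foliation of codimension $m$ on any complex manifold, the monomials of degree
larger than $m$ in the rational Chern classes of the normal bundle vanish. This
gives i).

For ii) we twist all bundles formally by the class $\lambda$. By
(\ref{proportional}) the total Chern class of the twist of $\sO_X\oplus T_X$ is
$1$. The twist of $\sO_U\oplus\sN|_U$ has the Chern roots $v+t_0,\ldots,v+t_m$.
Hence the twist of $T_\sF^\vee|_U$ by $-\lambda$ has the total Chern class
$$
\prod_{i=0}^m(1-v-t_i)^{-1}=\sum_{i\geq0}b_i\cdot(1-v)^{-(m+1+i)} .
$$
Its part of degree $j$ is the left hand side of (\ref{relation}). It vanishes for
$j>k$, since $T_\sF|_U$ is locally free of rank $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{foliation}]
If the theorem fails, then
\begin{equation}\label{contrary}
\mbox{either \ }d=-1,\mbox{ \ \ or \ \ }0\leq d\leq m-3\mbox{ \ and \ }
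2d\leq k-3 .
\end{equation}
Put $q=k-d-1$ and $e=m-d-1$. Then $1\leq q\leq k$ and $e\geq1$, and
Lemma~\ref{relations} applies in all degrees up to
$$
n-d-1=m+q=k+e.
$$
Let $R$ be the graded ring of polynomials in those $c_i$ with $i\leq q$. It
contains $h$ and $b_1,\ldots,b_q$.

\begin{claim}\label{truncate}
Let $\varphi\in R$ be homogeneous of degree $a$. If $i\leq m+q$ and $a+i>m$, then
$\varphi\cdot b_i=0$ in the cohomology of $X$.
\end{claim}

\begin{proof}
We may replace $\varphi$ and $b_i$ by monomials. For $i>m$ the claim is
Lemma~\ref{relations},~i). For $i\leq m$ multiply the second monomial by the
factors of $\varphi$, one at a time. Each step raises the degree by at most $q$.
So the first product of degree larger than $m$ has degree at most $m+q$, and it
is zero.
\end{proof}

\begin{claim}\label{vanish}
If $\varphi\in R$ is homogeneous of degree $a\leq m-1$, then
$v^{n-a}.\varphi=0$.
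\end{claim}

\begin{proof}
We use descending induction on $a$. Consider the numbers
$$
x_i=v^{n-a-i}.b_i.\varphi\mbox{ \ \ for \ \ }0\leq i\leq m-a,
$$
and the real polynomial
$$
p(t)=\sum_{i=0}^{m-a}\frac{x_i}{(m+i)!}\cdot t(t-1)\cdots(t-i+1).
$$
Its degree is at most $m-a$, and we have to show that $p(0)=0$.

Put $e'=\min\{e,m-a\}$. For $k<j\leq k+e'$ multiply (\ref{relation}) by
$v^{n-a-j}\varphi$. By Claim~\ref{truncate} the terms with $i>m-a$ vanish, and
the remaining sum is $\frac{(j+m)!}{j!}\,p(j)$. Hence
\begin{equation}\label{right}
p(k+1)=\cdots=p(k+e')=0.
\end{equation}

Put $q'=\max\{1,\min\{q,m-a-1\}\}$. By (\ref{bone}) one has $x_1=0$. For
$1\leq i\leq\min\{q,m-a-1\}$ the product $b_i\varphi$ lies in $R$, and its degree
is larger than $a$ and at most $m-1$. So $x_i=0$ by induction. Altogether
$x_1=\cdots=x_{q'}=0$, and therefore
\begin{equation}\label{left}
p(0)=p(1)=\cdots=p(q').
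\end{equation}

Since $q'\leq k$, Rolle's Theorem, applied to (\ref{right}) and (\ref{left}),
gives $q'+e'-1$ distinct zeros of the derivative of $p$. Moreover
\begin{equation}\label{count}
q'+e'\geq m-a+1.
\end{equation}
This is clear if $e'=m-a$. Otherwise $e'=e<m$, and we are in the second case of
(\ref{contrary}). Then $e\geq2$ and $q+e=n-2d-2\geq m+1$, and these two
inequalities imply (\ref{count}).

The derivative of $p$ has degree at most $m-a-1$, so it is zero. Thus $p$ is
constant, and by (\ref{right}) it vanishes.
\end{proof}

Applying Claim~\ref{vanish} to the powers of $h$ one finds
$$
v^{k+1}.\lambda^{m-1}=v^{k+1}.(v+h)^{m-1}=
\sum_{a=0}^{m-1}\binom{m-1}{a}\,v^{n-a}.h^a=0.
$$
In both cases of (\ref{contrary}) one has $d\leq m-2$, so this contradicts
Proposition~\ref{inequality}.
\end{proof}

For $d=m-2$ only one of the relations (\ref{relation}) is available. If $m=2$, an
inequality can replace the missing second one.

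\begin{proof}[Proof of Addendum~\ref{codim2}]
Assume that $S$ is finite. Since $n=k+2\geq5$, Lemma~\ref{relations},~i) applies
in degrees $3$ and $4$. Hence all monomials of degree at least $3$ in $c_1$ and
$c_2$ vanish. For $j=k+1=n-1$ the relation (\ref{relation}) reads
\begin{equation}\label{single}
v^{n-1}+\kappa\,v^{n-3}b_2=0,\mbox{ \ \ with \ \ }
\kappa=\binom{n+1}{4}\Big/\binom{n+1}{2}.
\end{equation}
Multiplying by $h$ one gets $v^{n-1}.h=0$.

No curve lies in $S$, so $v$ is nef by Lemma~\ref{extension}. Therefore
$$
\ell=v+sh=(1-s)v+s\lambda
$$
is a K\"ahler class for $0<s\leq1$. Substituting $v=\ell-sh$ in (\ref{single})
gives $\ell^{n-3}\,\Pi=0$, where
$$
\Pi=\ell^2-(n-1)s\,\ell h+\gamma\mbox{ \ \ and \ \ }
\gamma=\binom{n-1}{2}s^2h^2+\kappa\,b_2 .
$$
So $\Pi$ is a real primitive class of type $(2,2)$, and the Hodge-Riemann
relations say that $\Pi^2.\ell^{n-4}\geq0$. Using $\ell^{n-3}\,\Pi=0$ and
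$h\gamma=\gamma^2=0$ one obtains
$$
0\leq\Pi^2.\ell^{n-4}=\Pi.\gamma.\ell^{n-4}=\gamma.\ell^{n-2}=
(n-1)s\,\ell^{n-1}.h-\ell^n .
$$
For $s\to0$ this becomes $v^n\leq0$. Then
$v^{k+1}.\lambda=v^n+v^{n-1}.h\leq0$, contradicting
Proposition~\ref{inequality}.
\end{proof}

\section{The class of the discriminant}\label{class}

From now on $f:X\to Y$ is a map as in Theorem~\ref{discriminant}, and
$$
v=\lambda-\frac{1}{m+1}f^*K_Y .
$$
Let $C\subset Y$ be the intersection of general members of $m-1$ very ample
linear systems, with $C=Y$ if $m=1$. The curve $C$ meets $\Sigma$ transversally,
and only in general points of the $\Delta_i$. By Bertini's Theorem $f$ is
transversal to $C$. So $W=f^{-1}(C)$ is non-singular of dimension $k+1$, and
$\Omega^1_W$ is ample, as a quotient of $\Omega^1_X|_W$.

The relation between critical points and Euler characteristics used below is
classical, see \cite{Iv71} and \cite[Example 14.1.5]{Fu98}.

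\begin{lemma}\label{coefficients}
One has $(-1)^{k+1}(\chi_i-\chi_0)>0$ for $i=1,\ldots,r$.
\end{lemma}

\begin{proof}
Choose $y\in C\cap\Delta_i$ and a small closed disk in $C$ with center $y$ and
coordinate $t$. Let $T\subset W$ be the preimage of the disk, let
$\phi=t\circ f$, and let $Z\subset T$ be the zero scheme of $d\phi$. Its support
lies in $f^{-1}(y)$.

The scheme $Z$ is not empty. In fact, let $x\in f^{-1}(y)$ be a critical point of
$f$. By transversality the line $T_yC$ is not contained in the image of $df_x$.
Hence $T_xW={\rm Ker}(df_x)$, and $x\in Z$.

Let $\mu$ be the degree of the localized top Chern class of the section $d\phi$
of $\Omega^1_W|_T$. It is the intersection number of the zero section of
$\Omega^1_W|_Z$ with the normal cone of $Z$, which has pure dimension $k+1$. By
Fulton and Lazarsfeld (\cite{FL83}, see also \cite[Theorem 12.1]{Fu98}) a cone in
an ample vector bundle, whose dimension equals the rank of the bundle, has
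positive intersection number with the zero section. So $\mu>0$.

Taking real parts identifies $\Omega^1_W$ with the real cotangent bundle, and it
changes the orientation by $(-1)^{k+1}$. Thus $(-1)^{k+1}\mu$ is the total index
of the form $d\,{\rm Re}(\phi)$ on $T$. By the Poincar\'e-Hopf Theorem for
manifolds with boundary this index is $\chi(T)-\chi(T_-)$, where $T_-$ is the
preimage of the left half of the boundary circle. Finally $T$ retracts onto
$f^{-1}(y)$, and $T_-$ retracts onto a smooth fibre. So
$(-1)^{k+1}\mu=\chi_i-\chi_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{discriminant},~a)]
By Lemma~\ref{coefficients} it remains to determine the class of $\Delta$. The
additivity of the Euler characteristic and the Gauss-Bonnet formula give
$$
\Delta.C=(-1)^{k+1}\big(\chi(W)-\chi(C)\cdot\chi_0\big)=
\int_W\ch_{k+1}(\Omega^1_W-f^*\Omega^1_C).
$$
The conormal bundle of $W$ is the pullback of that of $C$. So the virtual bundle
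$\Omega^1_W-f^*\Omega^1_C$ is the restriction of $\Omega^1_X-f^*\Omega^1_Y$, and
$$
\Delta.C=f_*\ch_{k+1}(\Omega^1_X-f^*\Omega^1_Y).C.
$$
This holds for all choices of the very ample systems. By the Hodge Index Theorem
the two divisor classes are numerically equivalent. Using (\ref{proportional}) and
$f_*(\lambda^j)=0$ for $j<k$, one finds
$$
\Delta\equiv\binom{n+1}{k+1}f_*(\lambda^{k+1})-
\binom{n+1}{k}f_*(\lambda^k)\cdot K_Y .
$$
Since $\binom{n+1}{k}=\frac{k+1}{m+1}\binom{n+1}{k+1}$, the right hand side is
$\binom{n+1}{k+1}f_*(v^{k+1})$.
\end{proof}

\section{Positivity of the discriminant}\label{positivity}

\subsection{Fibre integrals}
Consider a holomorphic submersion of relative dimension $k$, and a semipositive
$(1,1)$-form $\tau$ on its source which is positive on the fibres. The fibre
integral $\alpha$ of $\tau^{k+1}$ is given by
\begin{equation}\label{fibreintegral}
\alpha[\xi]=(k+1)\int_{\rm fibre}\tau[\tilde\xi]\cdot\tau^k ,
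\end{equation}
where $\tilde\xi$ is the lift of $\xi$ which is $\tau$-orthogonal to the fibre.

\begin{lemma}\label{powers}
Let $M$ and $Y'$ be projective manifolds, and let $X'\subset M\times Y'$ be a
closed subscheme such that $g:X'\to Y'$ is flat of relative dimension $k$. Let
$\eta$ be a $\Q$-divisor class on $M$, represented by a smooth semipositive form
$\tau$, and put $P=g_*(\eta^{k+1})$.

For an irreducible subvariety $V\subset Y'$ of dimension $j>0$ let $\alpha_V$ be
the fibre integral of $\tau^{k+1}$ over the cycle $g^*[V]$. It is a smooth
semipositive form on a dense Zariski open subset $V_0$ of $V$, and
$$
P^j.V=\int_{V_0}\alpha_V^j .
$$
In particular $P$ is nef.
\end{lemma}

\begin{proof}
Choose $V_0$ non-singular, and such that desingularizations of the components of
$g^{-1}(V)$ are smooth over $V_0$. Then $\alpha_V$ is smooth and semipositive on
$V_0$.

The operation $\beta\mapsto g_*(\eta^{k+1}\cap g^*\beta)$ is a bivariant class.
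Since $Y'$ is non-singular, it is the intersection with $P$
\cite[Section 17.4]{Fu98}. We apply it $j$ times and use flat base change. This
shows that $P^j.V$ is the degree of $\prod_{i=1}^j{\rm pr}_i^*\eta^{k+1}$ on the
$j$-fold fibre product of $g^{-1}(V)$ over $V$.

The fibre product is flat over $V$, so each of its components dominates $V$. Hence
the degree is the integral of $\bigwedge_i{\rm pr}_i^*\tau^{k+1}$ over the part
lying above $V_0$. By Fubini's Theorem it equals $\int_{V_0}\alpha_V^j$.
\end{proof}

\subsection{Arbitrary targets}

\begin{proof}[Proof of Theorem~\ref{discriminant},~b) and c)]
Apply Lemma~\ref{extension} to the foliation of $U=f^{-1}(Y_0)$ by the fibres, and
to the map $f^*\Omega^m_Y\to\Omega^m_X$. Let $\eta=\pi^*v-\frac{1}{m+1}E$ be the
class of $\tilde\sigma$ on $\tilde X$.

The fibres of $f$ define a morphism from $Y_0$ to the Hilbert scheme of
$\tilde X$. Choose a projective manifold $Y'$ and a birational morphism
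$\delta:Y'\to Y$, which is an isomorphism over $Y_0$, such that this morphism
extends to $Y'$. We obtain a flat family $g:X'\to Y'$ in $\tilde X\times Y'$.

By Lemma~\ref{powers} the class $P=g_*(\eta^{k+1})$ is nef. By
(\ref{fibreintegral}) and Proposition~\ref{strict} the fibre integral of
$\sigma^{k+1}$ is a K\"ahler form on $Y_0$. So Lemma~\ref{powers} also gives
\begin{equation}\label{null}
P^{\dim V}.V>0\mbox{ \ \ for each subvariety $V\subset Y'$ which meets $Y_0$.}
\end{equation}
In particular $P$ is big.

The classes $P$ and $\delta^*f_*(v^{k+1})$ agree in the rational Chow group of
$Y_0$. Hence they differ by a $\Q$-divisor supported in $Y'\setminus Y_0$. By
part~a), $P$ is therefore numerically equivalent to a $\Q$-divisor $P_0$ with
support in $Y'\setminus Y_0$. The divisor $\delta_*P_0$ is big, and it is a linear
combination of the $\Delta_i$. Since all the coefficients of $\Delta$ are
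positive, $\nu\Delta-\delta_*P_0$ is effective for $\nu\gg0$. This proves b).

By Nakamaye's Theorem (\cite{Na00}, see also \cite[Theorem 10.3.5]{La04}) the
augmented base locus of a nef and big divisor is the union of the subvarieties on
which its top self-intersection is zero. By (\ref{null}) the augmented base locus
of $P_0$ does not meet $Y_0$. So for each $y\in Y_0$ some multiple $\nu P_0$ is
linearly equivalent to $A+D$, with $A$ ample, $D$ effective and $y\notin D$.

Let $s_D$ be the section defining $D$. For $s\in H^0(Y',\sO_{Y'}(iA))$ the product
$s\cdot s_D^i$ is a section of $\sO_{Y'}(i\nu P_0)$, hence a regular function on
$Y_0$. Since $A$ is ample, the non-vanishing loci of these functions contain a
basis of Zariski neighborhoods of $y$. Thus $\sO_{Y_0}$ is ample, which means that
$Y_0$ is quasi-affine.
\end{proof}

\subsection{Targets of constant curvature}

\begin{proof}[Proof of Addendum~\ref{ample}]
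On an abelian variety or on $\BP^m$ each big divisor is ample. So i) follows from
Theorem~\ref{discriminant},~b).

Assume that $Y$ is a ball quotient, with K\"ahler form $\omega_Y$ normalized in
the same way as $\omega$. As in \cite{KM10} consider $\tau=\omega-f^*\omega_Y$.
This form represents $v$, it is semipositive by the Schwarz Lemma, and it agrees
with $\omega$ on the fibres.

As above, choose a birational morphism $\delta:Y'\to Y$ and a flat family
$X'\subset X\times Y'$, this time with $\delta$ an isomorphism over the open set
$Y_1\subset Y$ over which $f$ is flat. We apply Lemma~\ref{powers} to $\tau$. The
class $P=g_*(v^{k+1})$ is nef, and $\delta_*P=f_*(v^{k+1})$ is numerically a
positive multiple of $\Delta$.

\begin{claim}\label{allV}
If an irreducible subvariety $V\subset Y'$ of dimension $j>0$ meets $Y_1$, then
$P^j.V>0$.
\end{claim}

\begin{proof}
Let $y\in V\cap Y_1$ be a general point. By Lemma~\ref{powers} it is enough to
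show that $\alpha_V[\xi]>0$ for all non-zero $\xi\in T_yV$.

There is a non-empty non-singular open subset $Z$ of the reduced fibre over $y$,
along which $f^{-1}(V)_{\rm red}\to V$ is a submersion. Assume that
$\alpha_V[\xi]=0$. Then (\ref{fibreintegral}) shows that at each point of $Z$ the
vector $\xi$ has a lift $w$ with $\tau[w]=0$, that is with $\|w\|=\|\xi\|$.

The pullback $\theta$ of the covector $\langle\,\cdot\,,\xi\rangle$ is a
holomorphic section of $\Omega^1_X|_Z$. The Schwarz Lemma gives
$\|\theta\|\leq\|\xi\|$, and $\theta(w)=\|\xi\|^2$ gives the opposite inequality.
So $\|\theta\|$ is a non-zero constant, contradicting Lemma~\ref{length}.
\end{proof}

An equidimensional morphism between manifolds is flat. Hence in case ii) one has
$Y'=Y_1=Y$, and $\Delta$ is ample by Claim~\ref{allV} and the Nakai-Moishezon
criterion.

In case iii) the set $Y\setminus Y_1$ is finite. If $C\subset Y$ is an
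irreducible curve with strict transform $C'$, then
$$
\delta_*P.C=P.\delta^*C\geq P.C'>0.
$$
So $\Delta$ has positive degree on each curve. Since $\Delta$ is effective and
non-zero, one also has $\Delta^2>0$, and $\Delta$ is ample.
\end{proof}

\section{Foliations with small singular locus}\label{examples}

The following examples show how far Theorem~\ref{foliation} could be improved.

\begin{example}\label{oneforms}
In each dimension there are compact arithmetic ball quotients $X$ whose Albanese
map is an immersion (a result of Eyssidieux, see \cite{LP24}). For such an $X$ the
bundle $\Omega^1_X$ is generated by its global sections. So $m$ general
holomorphic one-forms are linearly independent outside of a subvariety of
codimension $k+1$. They are closed, and hence they define a foliation of
codimension $m$ with $\dim S\leq m-1$.

Thus Addendum~\ref{codim2} is optimal, and foliations of codimension one have to
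be allowed in Corollary~\ref{isolated}. For $k\geq2m-2$ the smallest possible
value of $\dim S$ is either $m-2$ or $m-1$.
\end{example}

\begin{example}\label{curves}
Let $A$ be a sufficiently ample divisor on any ball quotient $X$ of dimension
$n\geq2$. A general section of $T_X(A)$ has finitely many zeros, and it defines a
foliation with $k=1$, with $m=n-1$ and with $\dim S=0$. So a lower bound for
$\dim S$ which grows with $m$ has to depend on $k$ as well.
\end{example}

\end{document}
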